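\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroalph}{Corollary}
\renewcommand{\thecoroalph}{\Alph{coroalph}}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frS}{\mathfrak{S}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\pD}{{}^{p}\!D}

\begin{document}
\title[Oriented configurations and prime tuples]{Oriented configurations and the Chowla and Hardy--Littlewood conjectures over $\bbF_q[t]$}
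\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We prove Chowla's conjecture on $k$-point correlations of the M\"obius function, and the Hardy--Littlewood conjecture on prime $k$-tuples, in $\bbF_q[t]$ for every odd $q$ larger than a constant depending only on $k$. The field is fixed and may be a prime field. The error terms save a power and are uniform in the shifts.

The M\"obius function records the action of Frobenius on the orientations of a configuration of roots. Following the strategy of Palmer's stability theorem for oriented configuration spaces, we show that cohomology twisted by this orientation vanishes in a linear range of degrees, by finding a map out of it which is both injective and zero.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\noindent Let $\mu$ and $\Lambda$ be the M\"obius and von Mangoldt functions of $\bbF_q[t]$. Thus $\mu(F)=(-1)^w$ if $F$ is a product of $w$ distinct primes, $\Lambda(F)=\deg P$ if $F$ is a positive power of a prime $P$, and both are zero otherwise. Primes and divisors are always monic, and $\mu$ and $\Lambda$ ignore the leading coefficient of $F$. For $c_1,\dots,c_k\in\bbF_q[t]$ the \emph{singular series} is
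\begin{equation*}
\frS=\prod_P\Bigl(1-\frac{\nu_P}{|P|}\Bigr)\Bigl(1-\frac1{|P|}\Bigr)^{-k},
\end{equation*}
where $|P|=q^{\deg P}$ and $\nu_P$ is the number of residue classes modulo $P$ occupied by the $c_j$.

\begin{mainthm}
For each $k\geq1$ there is a constant $q_0(k)$ with the following property. If $q\geq q_0(k)$ is an odd prime power, $n\geq1$, and $c_1,\dots,c_k\in\bbF_q[t]$ are distinct polynomials of degree $n$, then
\begin{align}
\Bigl|\sum_{\deg f<n}\mu(c_1+f)\cdots\mu(c_k+f)\Bigr|&\leq q^{\,n+1-n/(36k)},\label{eq:chowla}\\
\Bigl|\sum_{\deg f<n}\Lambda(c_1+f)\cdots\Lambda(c_k+f)-\frS\,q^n\Bigr|&\leq q^{\,n+1-n/(108k^2)}.\label{eq:HL}
\end{align}
\end{mainthm}

\noindent Taking $c_j=t^n+h_j$, for fixed distinct $h_j$, and letting $n\to\infty$ gives the usual forms of the two conjectures.

\begin{rmk}
The theorem does not cover even $q$ or small $q$, and $q_0(k)$ is enormous. For \eqref{eq:chowla} one may take $q_0(k)=C^{36k^2}$ with $C=4\cdot17^7$. What matters is that $q_0(k)$ depends neither on $n$ nor on the characteristic.
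\end{rmk}

An \emph{orientation} of a configuration of points is an ordering up to even permutations. For squarefree $F$ of degree $n$, Frobenius preserves or swaps the two orientations of the roots of $F$ according to the sign $(-1)^n\mu(F)$. So \eqref{eq:chowla} concerns the oriented configuration spaces studied by Palmer \cite{Palmer}, and we take our strategy from that paper, although none of its theorems is used. Palmer shows that a homology group is zero by mapping onto it with a map which is also the zero map. Points are added to the configuration two at a time, and the map is zero because of a factorisation which splits off a loop of the new points. We do the dual of this in \'etale cohomology, adding many pairs of points at once. The comparison is explained in \S\ref{sec:sketch}.

\subsection{Background}

\subsubsection*{Growing $q$}
For fixed $n$ and $q\to\infty$, Chowla's conjecture was proved by Carmon and Rudnick \cite{CR}, and the Hardy--Littlewood conjecture by Bary-Soroker \cite{BS}. Gorodetsky and Sawin \cite{GS} improved the error terms for pairs. These results give no information as $n\to\infty$.

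\subsubsection*{Fixed $q$}
The closest results known to us are those of Sawin and Shusterman \cite{SS}. For $q$ a power of an odd prime $p$, they prove Chowla's conjecture for $k$ shifts when $q>p^2k^2e^2$, and the case $k=2$ of the Hardy--Littlewood conjecture when $q>685090\,p^2$. Their method uses the fact that $\mu$ behaves like a Dirichlet character on polynomials with a given derivative, and it never applies to $\bbF_p$ or $\bbF_{p^2}$. It does reach some fields of small characteristic which lie below our threshold.

For general $q$, Klurman, Mangerel and Ter\"av\"ainen \cite{KMT} proved a logarithmically averaged two-point Chowla conjecture. Infinitely many prime pairs were known for special shifts, such as constants and monomials; see \cite{CHLPT} and its references. As far as we know, neither asymptotic was known over a prime field for any $k\geq2$, and the Hardy--Littlewood asymptotic for $k\geq3$ was not known over any fixed field.

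\subsubsection*{Homological methods}
Ellenberg, Venkatesh and Westerland \cite{EVW} showed how a linear range of homological stability, together with exponential bounds on Betti numbers, gives arithmetic results for fixed large $q$. See \cite{LL,Ma} for later developments. Those works study finite covers of configuration spaces, whose cohomology can be computed over $\mathbb{C}$. Our spaces are linear sections of products of configuration spaces, and we work directly in characteristic $p$. In this we follow Sawin \cite{Sawin1,Sawin2}, who treats a single factorisation function in short intervals and in progressions to squarefree moduli. Combining Artin vanishing with local monodromy along a linear subspace is familiar from the theory of hyperplane arrangements \cite{CDO}. Our bound on Betti numbers uses the method of Katz \cite{Katz}.

\subsection{Corollaries}

\begin{coroalph}\label{cor:A}
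Let $q\geq q_0(k)$ be odd, with $q>k$. For all large $n$, and any distinct $c_1,\dots,c_k$ of degree $n$, the number of $f$ of degree less than $n$ for which every $c_j+f$ is irreducible is $(1+o(1))\,\frS\,q^n/n^k$, uniformly in the $c_j$, and this is positive. In particular, for any distinct $h_1,\dots,h_k$ there are infinitely many $F$ such that $F+h_1,\dots,F+h_k$ are all irreducible.
\end{coroalph}

\begin{coroalph}\label{cor:B}
Let $q\geq q_0(2)$ be odd. Every polynomial in $\bbF_q[t]$ of sufficiently large degree $n$ is a sum of two irreducible polynomials of degree $n$.
\end{coroalph}

\noindent So the twin prime and Goldbach conjectures hold in $\bbF_p[t]$ for all but finitely many primes $p$.

\subsection*{Layout of the paper}
Section \ref{sec:setup} introduces the spaces and sheaves, and section \ref{sec:sketch} outlines the argument. Section \ref{sec:vanishing} proves the vanishing theorem and section \ref{sec:betti} bounds Betti numbers. The Main Theorem is deduced in section \ref{sec:proof} and the corollaries in section \ref{sec:cor}. The local analysis, which we call the factorisation lemma, is carried out in Appendix \ref{app}.

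%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Definitions and set-up}\label{sec:setup}

We work over an algebraically closed field $\kappa$ of characteristic different from $2$. Sheaves are $\bbQ_\ell$-sheaves, for a prime $\ell$ invertible in $\kappa$.

\subsection{Shifted configurations}

Fix integers $k\geq1$ and $n\geq m\geq1$, a squarefree polynomial $b$ of degree $n-m$, and distinct polynomials $c_1,\dots,c_k$ of degree $n$. The case $b=1$ is enough for \eqref{eq:chowla}.

\begin{defn}
Let $U\subseteq\bbA^m$ be the space of polynomials $f$ of degree less than $m$ such that every $c_j+bf$ is squarefree.
\end{defn}

\noindent Ordering the roots of each $c_j+bf$ gives a $(\Sigma_n)^k$-torsor over $U$. Choose any representations $\rho_2,\dots,\rho_k$ of $\Sigma_n$, and let $\calF$ be the lisse sheaf on $U$ associated to
\begin{equation*}
\sgn\boxtimes\rho_2\boxtimes\cdots\boxtimes\rho_k .
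\end{equation*}
The first factor is the orientation of the roots of $c_1+bf$. The geometric content of the paper is the following.

\begin{thm}\label{thm:vanishing}
Let $r=\lfloor m/(9k)\rfloor$. Then $H^i(U;\calF)=0$ for $i<r$.
\end{thm}

\subsection{A compactification}

Let $V_d$ be the space of polynomials of degree at most $d$, regarded as sections of $\calO(d)$ on $\bbP^1$. Write $\beta$ for $b$ regarded as an element of $V_{n-m+1}$. It vanishes at the roots of $b$ and at $\infty$, and \emph{all of its zeros are simple}. Put
\begin{equation*}
B=V_{m-1}\oplus\kappa,\qquad F_j(f,y)=\beta f+yc_j\in V_n\quad\text{for }(f,y)\in B.
\end{equation*}
If $(f,y)\neq0$ then $F_j(f,y)\neq0$: this is clear when $y=0$, and otherwise $F_j$ does not vanish at $\infty$.

The projective space $\bbP=\bbP(B)\cong\bbP^m$ contains $U$ as an open subset of the chart $y=1$. Let $\iota\colon U\to\bbP$ be the inclusion and set
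\begin{equation*}
K=R\iota_*\calF,\qquad\text{so that}\qquad H^*(U;\calF)=H^*(\bbP;K).
\end{equation*}
We will repeatedly use the following fact.
\begin{equation}\label{eq:jets}
\text{For an effective divisor $D$ with $\deg D\leq m$, the map $V_{m-1}\to H^0(D;\calO(m-1))$ is onto.}
\end{equation}

\subsection{Adding pairs of points}

\begin{defn}
Choose distinct points $z_1,\dots,z_r\in\bbP^1$ which are not zeros of $\beta$. Let $Z\subseteq\bbP$ be the locus where $F_1$ vanishes at least twice at each $z_i$.
\end{defn}

\noindent By \eqref{eq:jets}, $Z$ is a linear subspace of dimension $m-2r$. Its points are configurations to which $r$ coincident pairs have been added.

\subsection{Perverse sheaves}

We write $D^{\geq a}$ for complexes with no cohomology sheaves below degree $a$, and $\pD^{\geq a}$ for the perverse analogue. A lisse sheaf on a smooth variety of pure dimension $d$ lies in $\pD^{\geq d}$. We need two standard facts \cite[\S\S1.4, 2.2, 4.1]{BBD}.
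\begin{itemize}
\item[(P1)] Direct image $R\iota_*$ along an open immersion, and $i^!$ along a closed immersion, preserve $\pD^{\geq a}$. On a variety of dimension at most $d$ we have $\pD^{\geq a}\subseteq D^{\geq a-d}$.
\item[(P2)] Let $X$ be projective, $H$ a hyperplane section and $L\in\pD^{\geq a}(X)$. Then $H^i(X;L)\to H^i(H;L|_H)$ is injective for $i<a$, and $L|_H\in\pD^{\geq a-1}(H)$.
\end{itemize}
Fact (P2) follows from Artin's vanishing theorem for the affine variety $X\setminus H$. It does not require $H$ to be general.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sketch of the proof}\label{sec:sketch}

This section is only a guide, and nothing later depends on it.

\subsection{Oriented configuration spaces}

In \cite{Palmer}, the group to be killed is the relative homology of a stabilisation map. It receives a \emph{double} stabilisation map, which is shown to be surjective by means of a highly connected semi-simplicial resolution. The same map is shown to be zero by factorising it through the product of a smaller configuration space with a circle, along which the new points move. The two halves of the argument are independent.

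\subsection{Shifted configurations}

We have no stabilisation maps and no semi-simplicial resolution. In their place we use the restriction map
\begin{equation}\label{eq:res}
H^i(\bbP;K)\longrightarrow H^i(Z;K|_Z).
\end{equation}
Artin vanishing takes over the role of the resolution, and shows that \eqref{eq:res} is injective in a range.

To see that it is zero we look at the stalks of $K$ along $Z$. Each added pair has a loop which swaps its two points and so reverses the orientation. The difficulty is the hyperplane $y=0$, where all the $F_j$ coincide. For example, take $k=2$, $\rho_2=\sgn$ and a single pair. Near $y=0$ the sheaf looks like the square root of $c(c+y)$, where $c$ is the discriminant of the pair. The two signs cancel on the hyperplane itself, and the stalk is not zero. For fixed $y\neq0$, however, we have a nontrivial sheaf of rank one on a twice-punctured line, and this has no $H^0$. So one pair raises the lowest degree of the stalk by one.

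The factorisation lemma says that these gains add up, whatever the other roots are doing, provided that not too many roots have collided. The locus where too many have collided has large codimension, and can be removed by (P1).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The vanishing theorem}\label{sec:vanishing}

Theorem \ref{thm:vanishing} is empty when $r=0$, so assume that $r\geq1$. In particular $m\geq9$.

\subsection{Injectivity on cohomology}

\begin{lem}\label{lem:inj}
The map \eqref{eq:res} is injective for $i\leq m-2r$, and $K|_Z\in\pD^{\geq m-2r}(Z)$.
\end{lem}
\begin{proof}
By (P1), $K\in\pD^{\geq m}(\bbP)$. Apply (P2) to $2r$ successive hyperplanes cutting out $Z$.
\end{proof}

\subsection{Zero on cohomology}

For $x\in\bbP$ and $z\in\bbP^1$, let $e_{j,z}(x)$ be the order of vanishing of $F_j(x)$ at $z$ if this is at least $2$, and let it be $0$ otherwise.

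\begin{lem}[``Factorisation lemma'']\label{lem:fact}
Suppose that $m\geq4$ and $\sum_{j,z}e_{j,z}(x)\leq m$. If $F_1(x)$ has multiple zeros at $\nu$ distinct points where $\beta\neq0$, then the stalk $K_x$ lies in $D^{\geq\nu}$.
\end{lem}
\begin{proof}\renewcommand{\qedsymbol}{}
See Appendix \ref{app}.
\end{proof}

\noindent Let $Y\subseteq\bbP$ be the set of points at which some $F_j$ vanishes on $2G$, for some effective divisor $G$ of degree $3r$. It is closed, since $\Sym^{3r}\bbP^1$ is proper.

\begin{lem}\label{lem:bad}
We have $\dim Y\leq m-3r$, and $\sum_{j,z}e_{j,z}(x)\leq m$ for all $x\notin Y$.
\end{lem}
\begin{proof}
The divisors $G$ whose support contains exactly $w$ zeros of $\beta$ form a family of dimension at most $3r-w$. Fix one of them. The zeros of $\beta$ are simple, so multiplication by $\beta$ has rank $6r-w$ on sections over $2G$. Since $6r\leq m$, \eqref{eq:jets} shows that vanishing of $F_j$ on $2G$ imposes at least $6r-w$ independent linear conditions on $(f,y)$. Hence
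\begin{equation*}
\dim Y\leq\max_w\,\bigl(m-(6r-w)+(3r-w)\bigr)=m-3r.
\end{equation*}
If $x\notin Y$ then $\sum_z\lfloor e_{j,z}/2\rfloor<3r$ for each $j$. Since $e\leq3\lfloor e/2\rfloor$ whenever $e\neq1$, we get $\sum_{j,z}e_{j,z}\leq9kr\leq m$.
\end{proof}

\begin{lem}\label{lem:zero}
We have $H^i(Z;K|_Z)=0$ for $i<r$.
\end{lem}
\begin{proof}
Consider the exact sequence
\begin{equation*}
H^i_{Y\cap Z}(Z;K|_Z)\longrightarrow H^i(Z;K|_Z)\longrightarrow H^i(Z\setminus Y;K|_{Z\setminus Y}).
\end{equation*}
By Lemma \ref{lem:inj} and (P1), the $!$-restriction of $K|_Z$ to $Y\cap Z$ lies in $\pD^{\geq m-2r}$. Since $\dim(Y\cap Z)\leq m-3r$, it lies in $D^{\geq r}$. So the first group vanishes for $i<r$.

At a point of $Z\setminus Y$, Lemma \ref{lem:bad} allows us to apply Lemma \ref{lem:fact}, with $\nu\geq r$ because of the points $z_1,\dots,z_r$. So $K|_{Z\setminus Y}\in D^{\geq r}$, and the third group also vanishes for $i<r$.
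\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We have $r\leq m-2r$. So for $i<r$ the map \eqref{eq:res} is injective by Lemma \ref{lem:inj} and zero by Lemma \ref{lem:zero}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Betti numbers}\label{sec:betti}

Now let $\kappa=\overline{\bbF}_q$. Choose integers $0\leq s_j\leq n$ with $s_1=n$, and take $\rho_j$ to be the $s_j$-th exterior power of the permutation representation. This is induced from the representation $\sgn\boxtimes1$ of $\Sigma_{s_j}\times\Sigma_{n-s_j}$.

\begin{prop}\label{prop:betti}
For these $\rho_j$ we have $\sum_i\dim H^i(U;\calF)\leq C^{kn}$, where $C=4\cdot17^7$.
\end{prop}

\noindent We use three known results.
\begin{itemize}
\item[(B1)] If $X\subseteq\bbA^N$ is defined over a finite field by $R$ equations of degree at most $d$, then the zeta function of $X$ has at most $(4d+9)^{N+R}$ zeros and poles \cite{Bombieri}. In particular $|\chi_c(X)|\leq(4d+9)^{N+R}$.
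\item[(B2)] If a lisse sheaf $L$ of rank one on $X$ is trivialised by a Galois cover of degree prime to $q$, then $\chi_c(X;L)=\chi_c(X)$ \cite{Illusie1}.
\item[(B3)] If $X\subseteq\bbA^N$ is closed and smooth of pure dimension $d\geq1$, $L$ is lisse and $H$ is a general hyperplane, then $H^i(X;L)\to H^i(X\cap H;L)$ is bijective for $i<d-1$ and injective for $i=d-1$. This is due to Deligne; see \cite[Corollary 3.4.1]{KatzACT}.
\end{itemize}

\begin{proof}
Write $F_j=c_j+bf$. Let $X\to U$ be the finite \'etale cover which parametrises factorisations $F_j=d_je_j$, for all $j$, with $d_j$ monic of degree $s_j$. Then $H^*(U;\calF)=H^*(X;L)$, where $L$ is the product of the sign sheaves of the $d_j$. It has rank one and order at most $2$.

Discriminants have large degree, so we avoid using them as equations. The polynomial $F_j$ is squarefree if and only if there are polynomials $u_j,v_j$ with
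\begin{equation*}
u_jF_j+v_jF_j'=1,\qquad\deg u_j<n-1,\quad\deg v_j<n.
\end{equation*}
This is a square linear system for $(u_j,v_j)$, and its determinant is a nonzero constant times the discriminant of $F_j$. Taking the free coefficients of $f,d_j,e_j,u_j,v_j$ as coordinates therefore embeds $X$ as a closed subvariety of an affine space of dimension at most $4kn$. It is defined by at most $3kn$ equations of degree at most $2$.

Cut by general hyperplanes to obtain $X=X_m\supset X_{m-1}\supset\cdots\supset X_0$, with $X_i$ smooth and affine of pure dimension $i$ (or empty), and put $X_{-1}=\varnothing$. By Poincar\'e duality, (B2) and (B1),
\begin{equation*}
|\chi(X_i;L)|=|\chi_c(X_i)|\leq17^{7kn}.
\end{equation*}
By (B3) and Artin vanishing, $H^*(X_i,X_{i-1};L)$ is concentrated in degree $i$. Its dimension is therefore $|\chi(X_i;L)-\chi(X_{i-1};L)|$. Summing over $i$, the total dimension of $H^*(X;L)$ is at most $2(m+1)17^{7kn}\leq C^{kn}$.
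\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{M\"obius in progressions}

For $F\in\bbF_q[t]$ of degree $n$ and $0\leq s\leq n$, define
\begin{equation*}
\omega_s(F)=\mu^2(F)\sum_{a\mid F,\ \deg a=s}\mu(a).
\end{equation*}
Thus $\omega_n=\mu$. For squarefree $F$, the trace of Frobenius on the $s$-th exterior power of the permutation representation on the roots of $F$ is $(-1)^s\omega_s(F)$.

\begin{thm}\label{thm:prog}
Let $q$ be odd and $n\geq m\geq1$. Let $b\in\bbF_q[t]$ be squarefree of degree $n-m$, and let $c_1,\dots,c_k\in\bbF_q[t]$ be distinct of degree $n$. Then for any $0\leq s_2,\dots,s_k\leq n$,
\begin{equation*}
\Bigl|\sum_{\deg f<m}\mu(c_1+bf)\prod_{j=2}^k\omega_{s_j}(c_j+bf)\Bigr|\leq C^{kn}\,q^{\,m+1/2-m/(18k)}.
\end{equation*}
\end{thm}
\begin{proof}
The variety $U$ and the sheaf $\calF$ of \S\ref{sec:betti} are defined over $\bbF_q$. Up to sign, the sum is the sum of the traces of Frobenius on $\calF$ over $U(\bbF_q)$. By the Grothendieck--Lefschetz formula, this is the alternating sum of the traces on the groups $H^i_c(U_\kappa;\calF)$.

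The sheaf $\calF$ is self-dual. By Poincar\'e duality and Theorem \ref{thm:vanishing}, these groups vanish for $i>2m-r$. Their total dimension is at most $C^{kn}$ by Proposition \ref{prop:betti}. Since $\calF$ has finite monodromy, the eigenvalues on $H^i_c$ have absolute value at most $q^{i/2}$ \cite{Weil2}. The sum is thus at most $C^{kn}q^{m-r/2}$, and $r\geq m/(9k)-1$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:chowla}]
Take $b=1$, $m=n$ and all $s_j=n$. If $q\geq C^{36k^2}$ then $C^{kn}\leq q^{n/(36k)}$.
\end{proof}

\subsection{Prime tuples}

From now on $F_j=c_j+f$ and $f$ runs over the polynomials of degree less than $n$. We write $C_k$ for a constant depending only on $k$, which may change from line to line, and we assume that $q\geq2^{4k}$.

Recall that $\Lambda(F)=-\sum_{a\mid F}\mu(a)\deg a$, so that $\mu^2\Lambda=-\sum_ss\,\omega_s$. The functions $\Lambda$ and $\mu^2\Lambda$ differ only on proper prime powers, and each $F_j$ is one of these for at most $2q^{n/2}$ values of $f$. Hence
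\begin{equation}\label{eq:expand}
\sum_f\prod_j\Lambda(F_j)=\sum_{s\in\{0,\dots,n\}^k}N(s)\prod_j(-s_j)+O(C_k^nq^{n/2}),
\end{equation}
where $N(s)=\sum_f\prod_j\omega_{s_j}(F_j)$. Put $R=\lfloor n/(3k)\rfloor$. We treat separately the terms in which some $s_j$ exceeds $R$.

\begin{lem}\label{lem:large}
If $s_i>R$ for some $i$, then $|N(s)|\leq C^{kn}q^{\,n+1/2-n/(54k^2)}$.
\end{lem}
\begin{proof}
We may assume that $i=1$. Put $m=s_1$, so that $m>n/(3k)$. Passing to complementary divisors gives
\begin{equation*}
\omega_m(F_1)=\sum_{b\mid F_1,\ \deg b=n-m}\mu(b)\mu(F_1).
\end{equation*}
Only squarefree $b$ contribute, and there are at most $q^{n-m}$ of them. For each one, the $f$ with $b\mid F_1$ are the polynomials $f_0+bg$ with $\deg g<m$, for a fixed $f_0$ of degree less than $n-m$. Apply Theorem \ref{thm:prog} to $b$ and the polynomials $c_j+f_0$.
\end{proof}

\noindent The remaining terms are evaluated by a routine sieve calculation.

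\begin{lem}\label{lem:small}
$\displaystyle\sum_{s\in\{0,\dots,R\}^k}N(s)\prod_j(-s_j)=\frS\,q^n+O\bigl(C_k^nq^{\,n-R/(4k)}\bigr).$
\end{lem}
\begin{proof}
The left-hand side is
\begin{equation*}
\sum_f\prod_j\Bigl(-\mu^2(F_j)\sum_{a\mid F_j,\ \deg a\leq R}\mu(a)\deg a\Bigr).
\end{equation*}
Replace $\mu^2(F_j)$ by the sum of $\mu(e)$ over those $e$ with $e^2\mid F_j$ and $\deg e\leq R$. This changes nothing unless $F_j$ is divisible by the square of a polynomial of degree greater than $R$, which happens for at most $q^{n-R}$ values of $f$. Each $F_j$ has at most $2^n$ divisors, so the total error is $O(C_k^nq^{n-R})$.

For tuples $a=(a_j)$ and $e=(e_j)$, let $\delta(a,e)$ be the density of the polynomials $f$ such that $a_j$ and $e_j^2$ divide $c_j+f$ for all $j$. If all degrees are at most $R$, this is a congruence condition to a modulus of degree at most $3kR\leq n$. So exactly $\delta(a,e)q^n$ of our $f$ satisfy it, and the modified sum equals
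\begin{equation}\label{eq:trunc}
q^n\sum_{s,s'\in\{0,\dots,R\}^k}A(s,s')\prod_j(-s_j).
\end{equation}
Here $A(s,s')$ is the coefficient of $u^sv^{s'}$ in the power series
\begin{equation*}
E(u,v)=\sum_{a,e}\delta(a,e)\prod_j\mu(a_j)\mu(e_j)\,u_j^{\deg a_j}v_j^{\deg e_j}.
\end{equation*}
By the Chinese remainder theorem $E=\prod_PE_P$, where $E_P$ is the mean, over $f$ modulo $P^2$, of
\begin{equation*}
\prod_j\bigl(1-u_j^{\deg P}\mathbf{1}_{P\mid F_j}\bigr)\bigl(1-v_j^{\deg P}\mathbf{1}_{P^2\mid F_j}\bigr).
\end{equation*}
Since $\prod_P(1-u^{\deg P}/|P|)=1-u$, we may write
\begin{equation*}
E=G\cdot\prod_j(1-u_j),\qquad G=\prod_PG_P,\qquad G_P=E_P\prod_j\bigl(1-u_j^{\deg P}/|P|\bigr)^{-1}.
\end{equation*}

Let $\sigma=1/(4k)$ and consider the polydisc $|u_j|,|v_j|\leq q^\sigma$. The product defining $E_P$ equals $1$ outside a set of density at most $k/|P|$, and is always $O_k(|P|^{2k\sigma})$. So $G_P=O_k(1)$ for every $P$. If $P$ divides none of the differences $c_i-c_j$, then it divides at most one $F_j$. In that case
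\begin{equation*}
E_P=1-\sum_ju_j^{\deg P}/|P|+O_k(|P|^{2\sigma-2}),\qquad\text{so}\qquad G_P=1+O_k(|P|^{-3/2}).
\end{equation*}
There are at most $k^2n$ other primes. Hence $G$ is holomorphic on the open polydisc and bounded there by $C_k^n$. Cauchy's estimate gives
\begin{equation*}
|A(s,s')|\leq C_k^n\,q^{-\sigma\sum_j(s_j+s_j')}.
\end{equation*}
As $q^\sigma\geq2$, extending the sum in \eqref{eq:trunc} to all $s,s'$ costs $O(C_k^nq^{n-\sigma R})$. The extended sum is
\begin{equation*}
(-1)^k\,\partial_{u_1}\cdots\partial_{u_k}E(1,1)=G(1,1).
\end{equation*}
Finally $E_P(1,1)=1-\nu_P/|P|$, so $G(1,1)=\frS$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:HL}]
We have $R/(4k)\geq n/(12k^2)-1/4$. So by \eqref{eq:expand} and Lemmas \ref{lem:large} and \ref{lem:small}, the left-hand side of \eqref{eq:HL} is at most $C_k^nq^{\,n+1-n/(54k^2)}$. It now suffices to take $q\geq C_k^{108k^2}$.
\end{proof}

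%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:A}]
Since $\nu_P\leq k<q$, we have
\begin{equation*}
\frS\geq\prod_P(1-k/|P|)(1-1/|P|)^{-k}>0,
\end{equation*}
and this bound depends only on $q$ and $k$. Proper prime powers contribute $O_k(n^kq^{n/2})$ to the sum in \eqref{eq:HL}. Every other nonzero term equals $n^k$, and comes from an $f$ for which all the $c_j+f$ are irreducible. For the last statement take $c_j=t^n+h_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Given $N$ of degree $n$, choose $c_1$ of degree $n$ with a different leading coefficient, and put $c_2=c_1-N$. By Corollary \ref{cor:A} there is an $f$ for which $c_1+f$ and $c_2+f$ are irreducible of degree $n$. Then $N$ is the sum of $c_1+f$ and $-(c_2+f)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
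\appendix
\section{Proof of the factorisation lemma}\label{app}

\subsection{Milnor fibres}

Let $S$ be the strict henselisation of $\bbA^1$ at a closed point. Let $\eta$ be its generic point and $\bar\eta$ a separable closure of $\eta$. Suppose given a scheme $X$ of finite type over $S$, a closed point $x$ of its special fibre, and a lisse sheaf $\calG$ on an open subset $X^\circ$ of its generic fibre. Write $X_{(x)}$ for the strict henselisation, and define
\begin{equation*}
\Psi_x(\calG)=R\Gamma\bigl((X_{(x)}\times_S\bar\eta)\times_XX^\circ;\calG\bigr)\in D^{\geq0}.
\end{equation*}
This is the stalk at $x$ of the nearby cycles of the derived direct image of $\calG$ on the generic fibre. It has two standard properties.
\begin{itemize}
\item[(N1)] It is unchanged by pulling back along a smooth $S$-morphism. This is smooth base change.
\item[(N2)] On a fibre product over $S$ we have $\Psi_{(x_1,x_2)}(\calG_1\boxtimes\calG_2)\cong\Psi_{x_1}(\calG_1)\otimes\Psi_{x_2}(\calG_2)$. This combines the K\"unneth formula for direct images over a field, a consequence of \cite[1.9]{Finitude}, with Gabber's K\"unneth formula for nearby cycles \cite[Th\'eor\`eme 4.7]{Illusie2}.
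\end{itemize}

\subsection{The proof}

\begin{proof}[Proof of Lemma \ref{lem:fact}]
Lift $x$ to a point $(f_0,y_0)$ of $B\setminus0$, still called $x$, and pull $U$, $\calF$ and $K$ back to $B\setminus0$. By smooth base change this does not affect $K_x$. We regard $B$ as a scheme over $\bbA^1$ by means of $y$, and take $S$ to be the strict henselisation at $y_0$.

\smallskip
\noindent\emph{Step 1. It is enough to show that $\Psi_x(\calF)\in D^{\geq\nu}$.}
If $y_0=0$, then $U$ misses the special fibre, so $K_x=R\Gamma(\mathrm{Gal}(\bar\eta/\eta);\Psi_x(\calF))$. Galois cohomology preserves $D^{\geq\nu}$. If $y_0\neq0$, then scaling by $y$ identifies the pair $(B,K)$ over $\bbA^1\setminus0$ with a constant family. A constant family is locally acyclic \cite[2.16]{Finitude}, so $K_x\cong\Psi_x(\calF)$.

\smallskip
\noindent\emph{Step 2. Local models.}
Write $e_{j,z}=e_{j,z}(x)$, and let $T$ be the finite set of $z$ for which some $e_{j,z}$ is nonzero. For $z\in T$, let $M_z$ be the scheme of tuples $(y,D_{1,z},\dots,D_{k,z},\bar f)$ in which
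\begin{itemize}
\item $y\in\bbA^1$, and $D_{j,z}$ is an effective divisor of degree $e_{j,z}$ on $\bbP^1$;
\item $\bar f$ is a section of $\calO(m-1)$ over the divisor $D_z=\sum_jD_{j,z}$;
\item $\beta\bar f+yc_j$ vanishes on $D_{j,z}$ for every $j$.
\end{itemize}
Let $M_z^\circ$ be the open subset where $y\neq0$ and every $D_{j,z}$ is reduced.

For $T'\subseteq T$, let $B_{T'}$ be the scheme of tuples $(f,y,(D_{j,z})_{j,\,z\in T'})$ such that $F_j(f,y)$ vanishes on $D_{j,z}$ and the divisors $D_z$ are pairwise disjoint. It contains a point $x'$ above $x$, given by $D_{j,z}=e_{j,z}\cdot z$. We have maps
\begin{equation*}
B\longleftarrow B_{T'}\longrightarrow\prod_{z\in T'}M_z,
\end{equation*}
where the product is taken over $\bbA^1$ and the second map restricts $f$ to each $D_z$.

The first map is \'etale at $x'$, by Hensel's lemma, because $e_{j,z}\cdot z$ is disjoint from the rest of the divisor of $F_j(x)$. The second map is smooth. Indeed $\sum_z\deg D_z\leq m$ by hypothesis, so by \eqref{eq:jets} it is a bundle of affine spaces over the open subset where the $D_z$ are disjoint. Write $x_z$ for the image of $x'$ in $M_z$.

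\smallskip
\noindent\emph{Step 3. The factorisation.}
Over $B_{(x)}$, the divisor of $F_j$ is the disjoint union of the $D_{j,z}$ and of some sections, one for each simple zero of $F_j(x)$. So the preimage of $U$ in $B_{(x)}$ is the preimage of $\prod_{z\in T}M_z^\circ$. On it, the $(\Sigma_n)^k$-torsor reduces to the subgroup
\begin{equation*}
\prod_{z\in T}\Gamma_z,\qquad\Gamma_z=\prod_j\Sigma_{e_{j,z}},
\end{equation*}
and the $\Gamma_z$-torsor is pulled back from $M_z^\circ$.

Restrict $\sgn\boxtimes\rho_2\boxtimes\cdots\boxtimes\rho_k$ to this subgroup. It becomes a direct sum of external products over $z\in T$ of representations of the $\Gamma_z$. In each of these, the factor $\Sigma_{e_{1,z}}$ acts by the sign character. Let $\calG_z$ denote the corresponding sheaves on $M_z^\circ$. By (N1) with $T'=T$, and (N2), the complex $\Psi_x(\calF)$ is a direct sum of complexes
\begin{equation*}
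\bigotimes_{z\in T}\Psi_{x_z}(\calG_z).
\end{equation*}
Every factor lies in $D^{\geq0}$, so the lemma follows from the next step.

\smallskip
\noindent\emph{Step 4. If $e_{1,z}\geq2$ and $\beta(z)\neq0$, then $H^0\Psi_{x_z}(\calG_z)=0$.}
By (N1) with $T'=\{z\}$, this group is the space of sections of $\calG_z$ over the open subset $W$ of $B_{(x)}\times_S\bar\eta$ on which all the $D_{j,z}$ are reduced. Since $B$ is smooth over $\bbA^1$, the scheme $B_{(x)}\times_S\bar\eta$ is integral and normal, so $W$ is connected. It therefore suffices to find an element of $\pi_1(W)$ which acts on $\calG_z$ by $-1$.

The section $\beta$ is invertible on each $D_{j,z}$ over $B_{(x)}$, because these divisors specialise to multiples of $z$. By \eqref{eq:jets}, the triples $(f,y,D)$ with $F_1|_D=0$ form a vector bundle over the space of divisors $D$ of degree $e_{1,z}$ which avoid the zeros of $\beta$. So the map $B_{(x)}\to\Sym^{e_{1,z}}\bbP^1$ given by $D_{1,z}$ is essentially smooth. The discriminant is reduced, as the characteristic is not $2$. Hence the discriminant of $D_{1,z}$ cuts out a reduced divisor in $B_{(x)}$, which is nonempty as $e_{1,z}\geq2$. Let $\xi$ be one of its generic points. The sign sheaf of $D_{1,z}$ is given by the square root of the discriminant, so it is ramified at $\xi$.

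We claim that $\xi$ lies over $\eta$, and that $D_{j,z}$ is reduced at $\xi$ for $j\geq2$. Consider
\begin{equation*}
I=\{(f,y,w)\in B\times\bbP^1:\ \beta(w)\neq0,\ F_1(f,y)\text{ vanishes twice at }w\}.
\end{equation*}
By \eqref{eq:jets} this is a vector bundle of rank $m-1$ over a curve, so it is irreducible of dimension $m$, and it dominates the $y$-line. The image of $\xi$ in $B$ has codimension one and lies in the image of $I$. As $\dim B=m+1$, it is the image of the generic point of $I$. In particular $\xi$ lies over $\eta$.

Now let $j\geq2$, and consider the points of $I$ with $y\neq0$ at which $F_j$ has a multiple zero $w'$ with $\beta(w')\neq0$. If $w'\neq w$, then the four linear conditions on $f$ are independent, since $m\geq4$. These points form a set of dimension at most $(m+1)-4+2=m-1$. If $w'=w$, then $w$ is one of the finitely many zeros of $c_j-c_1\neq0$, and the dimension is again at most $m-1$. So the generic point of $I$ is not of this kind, which proves the claim.

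The map $\bar\eta\to\eta$ is pro-\'etale, so $\xi$ lifts to a point of codimension one of $B_{(x)}\times_S\bar\eta$ with the same inertia. By the claim, this inertia group acts trivially on the points of $D_{j,z}$ for $j\geq2$, and it contains an element which permutes the points of $D_{1,z}$ oddly. That element acts on $\calG_z$ by $-1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
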